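\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{definition}[thm]{Definition}
\newtheorem{block}[thm]{}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Lb}{\mathcal{L}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\init}{in}

\title[Complete intersections with a common link]
{Complete intersection singularities with a common homology sphere link}
\author{Claude}
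\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the geometric genus, the Milnor number and the signature of an
isolated complete intersection surface singularity are not determined by its
link, even if the link is an integral homology sphere. For every $k$ we give
equations for a hypersurface in $\C^3$ and for $k$ complete intersections in
$\C^4$ which all have the same integral homology sphere link, and whose
geometric genera are pairwise different. In particular, neither the Casson
invariant nor any other invariant of $3$--manifolds computes the signature of
the Milnor fibre for this class of germs.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\begin{block}
The link of a normal surface singularity carries the same information as its
minimal good resolution graph \cite{Neumann}. A central problem, going back to
Artin and Laufer, is to decide under which hypotheses the link determines the
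geometric genus $p_g$. For complete intersections it is equivalent to ask this
for the Milnor number $\mu$, or for the signature $\sigma$ of the Milnor fibre.

Some hypothesis on the topology is needed. The hypersurfaces
$x^2+y^3+z^{18}=0$ and $z^2=y(x^4+y^6)$ have the same link, with first Betti
number $2$, but different geometric genera, see \cite[\S2.1]{NS-hyper}. One
therefore assumes that the link is a rational, or even integral, homology
sphere. Some hypothesis on the analytic structure is needed as well, and the
Gorenstein property does not suffice, as shown by Luengo-Velasco,
Melle-Hern\'andez and N\'emethi \cite{LMN}. However, in every published pair
known to us with a common rational homology sphere link and different
geometric genera, at least one germ is not a complete intersection. This leaves
the following question.

\smallskip
\emph{Is the geometric genus of an isolated complete intersection surface
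singularity determined by its link, if the link is a rational, or at least if
it is an integral, homology sphere?}
\smallskip

A positive answer is known within many families. These include suspensions of
irreducible plane curves \cite{MN}, Newton nondegenerate and superisolated
hypersurfaces \cite{BN,NS-hyper}, normal Gorenstein Newton nondegenerate Weil
divisors in toric varieties \cite{NS-Weil}, and splice quotients \cite{Okuma}.
Mendris and N\'emethi \cite{MN} conjectured a positive answer for all
hypersurfaces. For integral homology spheres, the Casson Invariant Conjecture
of Neumann and Wahl \cite{NW-Casson} predicts a positive answer together with
the formula $\sigma=8\lambda$, where $\lambda$ is the Casson invariant of the
link. N\'emethi and Okuma proved this formula for germs of splice type
\cite{NO-Casson}. Certain candidates for a topological formula are known to
fail for some complete intersections \cite{LMN,NS-hyper,NO-pg}, but this does
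not exclude the existence of another one.

We show that the answer is negative, already for integral homology spheres and
in codimension at most two. Moreover, there is no uniform bound on the number
of values of $p_g$ which such germs take on a single link.
\end{block}

\begin{block}
The proof is organized as follows. Section~\ref{s:prelim} collects the results
on splice type singularities which we use. In section~\ref{s:genus} we express
the geometric genus of certain germs as a lattice point count, plus the
geometric genus of one singular point on a weighted blow-up. The count depends
on a numerical semigroup which does not enter the resolution graph. The
argument is the one for filtered rings of Tomari and Watanabe \cite{TW}. It is
an instance of the principle that a computation sequence gives the exact value
of $p_g$ when all its restriction maps on sections are surjective, see
\cite{NS-hyper} and \cite[\S10]{NS-Weil}.

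In section~\ref{s:double} we write down the equations. We start with a
non-Gorenstein determinantal surface, whose double is a complete intersection
in $\C^4$, and perturb the two equations of this double. Such double structures
are classical in the theory of space curves, see Ferrand \cite{Ferrand} and
Valla \cite{Valla}. A determinantal singularity whose geometric genus is smaller
than that of a complete intersection with the same integral homology sphere link
appears in \cite{NO-pg}.

In section~\ref{s:blowup} we determine the weighted tangent cones and blow-ups
of our germs, and prove the theorem below. Section~\ref{s:ex} contains the
numerical values, and a much smaller pair, with a rational homology sphere link,
in which one germ is a Newton nondegenerate double point.
\end{block}

\begin{thm} \label{thm:main}
Let $k\geq 1$, and let $(X_0,0)\subset(\C^3,0)$ be the hypersurface
\[
  (z^2-x^5+t^{20k+3})^2 = z^7+t^{70k+11}.
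\]
It has an isolated singularity, and its link $\Sigma$ is an integral homology
sphere. There exist isolated complete intersection surface singularities
$(X_1,0),\ldots,(X_k,0)$ in $(\C^4,0)$, whose links are orientation
preservingly diffeomorphic to $\Sigma$, such that
\[
  p_g(X_j)=p_g(X_0)-4j,\qquad
  \mu(X_j)=\mu(X_0)-48j,\qquad
  \sigma(X_j)=8\lambda(\Sigma)+32j
\]
for $0\leq j\leq k$.
\end{thm}

\section{Preliminaries on splice type singularities} \label{s:prelim}

\begin{block}
Let $(X,0)$ be an isolated complete intersection surface singularity whose link
is a rational homology sphere. Take a good resolution, with $s$ exceptional
curves and canonical cycle $K$. The number $K^2+s$ depends only on the link. The
formulae of Laufer and Durfee \cite{Laufer,Durfee,Wahl} read
\begin{equation} \label{eq:LD}
  \mu = 12p_g+K^2+s,\qquad -\sigma = 8p_g+K^2+s.
\end{equation}
\end{block}

\begin{block}
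Let $n>0$ satisfy $n\equiv 3 \pmod{20}$, and set $m=(7n+1)/2$. We will only need
the following splice diagram.
\begin{center}
\begin{picture}(200,70)(0,0)
\put(60,35){\circle*{4}}  \put(140,35){\circle*{4}}
\put(20,55){\circle*{4}}  \put(20,15){\circle*{4}}
\put(180,55){\circle*{4}} \put(180,15){\circle*{4}}
\put(60,35){\line(1,0){80}}
\put(60,35){\line(-2,1){40}} \put(60,35){\line(-2,-1){40}}
\put(140,35){\line(2,1){40}} \put(140,35){\line(2,-1){40}}
\put(48,50){\makebox(0,0){$5$}}  \put(48,21){\makebox(0,0){$n$}}
\put(72,43){\makebox(0,0){$4$}}  \put(125,43){\makebox(0,0){$5m$}}
\put(152,50){\makebox(0,0){$7$}} \put(152,20){\makebox(0,0){$2$}}
\put(10,55){\makebox(0,0){$x$}}  \put(10,15){\makebox(0,0){$t$}}
\put(190,55){\makebox(0,0){$z$}} \put(190,15){\makebox(0,0){$w$}}
\end{picture}
\end{center}
Since $m\equiv 11\pmod{70}$, the weights around each node are pairwise coprime.
The edge determinant is $20m-70n=10>0$. The two nodes give the variables the
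weights
\[
\begin{array}{c|cccc}
        & t  & x   & z   & w   \\ \hline
  \wt_1 & 20 & 4n  & 10n & 35n \\
  \wt_2 & 70 & 14n & 10m & 35m
\end{array}
\]
The weight of a power series is the least weight of its monomials.
\end{block}

\begin{definition} \label{def:type}
A germ in $(\C^4,0)$ is of \emph{splice type $n$} if it is defined by equations
\[
  c_1z^2+c_2x^5+c_3t^n+h_1=0,\qquad
  c_4w^2+c_5z^7+c_6t^m+h_2=0,
\]
where $c_1,\ldots,c_6\in\C^*$, and $h_1,h_2\in\C\{t,x,z,w\}$ satisfy
$\wt_1(h_1)>20n$ and $\wt_2(h_2)>70m$.
\end{definition}

These are splice diagram equations, with higher order terms, for the above
diagram. The next statement is therefore a special case of known results.

\begin{thm} \label{thm:splice}
Let $(X,0)$ be of splice type $n$.
\begin{enumerate}[(i)]
\item \textup{(Neumann--Wahl \cite[Theorems 2.6 and 7.2]{NW-UAC}, see also
\cite{NW-ZHS})} The germ $(X,0)$ is a normal complete intersection surface
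singularity. Its link is the integral homology sphere given by the diagram. The
function $t$ cuts out a reduced irreducible curve, whose strict transform on the
minimal good resolution is smooth, and is transverse to the end curve
corresponding to the leaf $t$. In particular, the embedded resolution graph of
$t$ depends only on $n$.
\item \textup{(N\'emethi--Okuma \cite{NO-Casson})} We have $\sigma=8\lambda$. In
particular, by \eqref{eq:LD}, the geometric genus depends only on $n$.
\end{enumerate}
\end{thm}

\section{The geometric genus and weighted blow-ups} \label{s:genus}

\begin{block} \label{block:blowup}
{\bf The weighted blow-up.}
Let $(X,0)\subset(\C^N,0)$ be defined by an ideal $I$, and give the coordinates
$u_1,\ldots,u_N$ positive integral weights $\omega_1,\ldots,\omega_N$. The
induced filtration of $\cO_{X,0}$ has the graded ring
\[
  R=\C[u_1,\ldots,u_N]/\init(I),
\]
where $\init(I)$ is generated by the initial forms of the elements of $I$. We
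have $\dim R=\dim(X,0)$. Denote by $\m$ the homogeneous maximal ideal of $R$.

Let $W$ be the space defined by the functions
$\varepsilon^{-\wt(g)}g(\varepsilon^{\omega_1}u_1,\ldots,
\varepsilon^{\omega_N}u_N)$ for $g\in I$. Then $\varepsilon$ is a nonzerodivisor
on $W$, and $W\cap\{\varepsilon=0\}=\Spec R$. The group $\C^*$ acts on $W$ with
weights $(-1,\omega_1,\ldots,\omega_N)$. The quotient
\[
  X'=(W\setminus\{u=0\})/\C^*
\]
is the weighted blow-up of $X$. The map $X'\to X$ is projective, it is an
isomorphism over $X\setminus\{0\}$, and its exceptional set is $C=\Proj R$. We
always take $X$ to be a small Stein representative.
\end{block}

\begin{lemma}[cf. \cite{TW}] \label{lem:pg}
Assume that $X$ and $X'$ are normal surfaces, and that $R$ is Cohen--Macaulay.
Then
\[
  p_g(X,0)=\sum_{i\geq0}\dim H^2_\m(R)_i+\sum_{P\in C}p_g(X',P).
\]
\end{lemma}

\begin{proof}
By the Leray spectral sequence for a resolution of $X'$, it is enough to show
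that the first sum equals $h^1(X',\cO_{X'})$. Let $\Lb_i\subset\cO_{X'}$ be the
sheaf of invariant sections of $\varepsilon^i\cO_W$. We have exact sequences
\[
  0\to\Lb_{i+1}\to\Lb_i\to\cO_C(i)\to0,
\]
where $\cO_C(i)$ is associated with the graded module $R(i)$. Since $R$ has depth
two, $H^0(C,\cO_C(i))=R_i$, and $H^1(C,\cO_C(i))=H^2_\m(R)_i$. A weighted
homogeneous polynomial of degree $i$ gives a section of $\Lb_i$, which maps to
its class in $R_i$. Hence $H^0(X',\Lb_i)\to H^0(C,\cO_C(i))$ is onto. As the
fibres of $X'\to X$ have dimension at most one, we get
\[
  h^1(X',\Lb_i)=h^1(X',\Lb_{i+1})+\dim H^2_\m(R)_i.
\]
Finally, $H^1(X',\Lb_i)=0$ for large $i$ by relative Serre vanishing.
\end{proof}

\begin{definition} \label{def:cone}
Let $S\subset\N$ be a numerical semigroup and $j\geq1$. Assume that the first
coordinate $u_1=t$ has weight one. We say that $(X,0)$ has a \emph{cone of type}
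$(S,j)$ if there is an injective graded homomorphism of $\C[t]$-algebras
$R\subset\C[t,\rho]$, where $\deg\rho=j$, such that
\begin{enumerate}[(a)]
\item the images of $u_2,\ldots,u_N$ are divisible by $\rho$,
\item $\rho^s\in R$ for all large $s$,
\item the map $R/tR\to\C[\rho]$ is injective, with image
$\C[S]=\bigoplus_{s\in S}\C\rho^s$.
\end{enumerate}
In this case, denote by $(X^\flat,0)$ the germ at the origin of the strict
transform of $X$ under the substitution $u_i\mapsto t^{\omega_i}u_i$, $i\geq2$.
\end{definition}

By (a), the $t$-axis lies in $\Spec R$, and so it defines a point $P\in C$. The
above substitution describes the chart $t\neq0$ of the weighted blow-up. Thus
$(X^\flat,0)=(X',P)$. This germ has dimension two, and $C$ is defined in it by
$t=0$.

\begin{prop} \label{prop:twist}
Let $(X,0)$ be a complete intersection with a cone of type $(S,j)$, and assume
that $(X^\flat,0)$ is normal. Then $(X,0)$ is an isolated surface singularity,
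and the following hold.
\begin{enumerate}[(i)]
\item A good resolution graph of $(X,0)$ is determined by $j$ and by an embedded
resolution graph of $t$ on $(X^\flat,0)$.
\item We have
\[
  p_g(X,0)=p_g(X^\flat,0)+j\sum_{s\in\N\setminus S}s.
\]
\end{enumerate}
\end{prop}

\begin{proof}
By (a) and (b), the map $\C^2\to\Spec R$ is finite, and it maps $\{\rho\neq0\}$
isomorphically onto the complement of the $t$-axis. Hence $C$ is a rational
curve, unibranch at $P$ and smooth elsewhere. Moreover, $W$ is smooth at the
points where $\varepsilon=0$ and $\rho\neq0$.

Where $t\neq0$ the action of $\C^*$ is free, and so these points give smooth
points of $X'$. The remaining orbit $\{\varepsilon=t=0\}$ has stabilizer $\Z/j$.
A slice to this orbit has coordinates $(\varepsilon,t)$, of weights $(-1,1)$. It
gives a point $Q\in X'$ of type $A_{j-1}$, which is smooth if $j=1$. Therefore
$X'$ is normal along $C$, and smooth there outside $\{P,Q\}$. By properness,
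$(X,0)$ is an isolated singularity. Being a complete intersection, it is normal.

Now take an embedded resolution of $t$ at $P$, and the minimal resolution at $Q$.
This is a good resolution of $X$. Its graph arises from the graph at $P$ by
replacing the arrow with a rational vertex $C$, followed by a string of $j-1$
vertices with Euler number $-2$. On the slice at $Q$, the function $t$ of $X$
pulls back to $\varepsilon t$. It therefore has multiplicity one along $C$, along
the string, and along its noncompact zero curve through $Q$. The Euler number of
$C$ is then determined, since the divisor of $t$ has intersection number zero
with $C$. This proves (i).

The element $t$ is a nonzerodivisor in $R$, and $R/tR=\C[S]$ is a one dimensional
domain. Thus $R$ is Cohen--Macaulay, and we have exact sequences
\[
  0\to H^1_\m(\C[S])_{i+1}\to H^2_\m(R)_i
   \stackrel{t}{\longrightarrow} H^2_\m(R)_{i+1}\to0.
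\]
Here $H^1_\m(\C[S])=\C[\rho^{\pm1}]/\C[S]$, and $H^2_\m(R)_i=0$ for large $i$. It
follows that $\sum_{i\geq0}\dim H^2_\m(R)_i$ counts the lattice points $(i,s)$
with $s\notin S$ and $0\leq i<js$. Since $p_g(X',Q)=0$, statement (ii) follows
from lemma~\ref{lem:pg}.
\end{proof}

\section{Doubling a determinantal surface} \label{s:double}

\begin{block}
{\bf The minors.}
Consider a matrix of the form
\[
  \begin{pmatrix} a & b & c\\ b & d & e\end{pmatrix},
\]
and set
\[
  \Delta_0=ad-b^2,\quad \Delta_1=ae-bc,\quad \Delta_2=be-dc,\quad
  F=ae^2-2bce+dc^2.
\]
Expanding both sides, one verifies the identities
\begin{equation} \label{eq:syz}
\begin{aligned}
  a\Delta_2-b\Delta_1&=-c\Delta_0, &\qquad \Delta_1^2&=aF-c^2\Delta_0,\\
  b\Delta_2-d\Delta_1&=-e\Delta_0, &\qquad \Delta_1\Delta_2&=bF-ce\Delta_0,\\
  c\Delta_2-e\Delta_1&=-F,         &\qquad \Delta_2^2&=dF-e^2\Delta_0.
\end{aligned}
\end{equation}
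In particular, the two equations $\Delta_0=F=0$ have the same zero set as the
three minors. Given $\alpha,\beta,\kappa$, we also set
\[
  p=\alpha a+\beta b+\kappa c,\qquad
  H=\alpha^2a+2\alpha\beta b+\beta^2d+2\alpha\kappa c+2\beta\kappa e.
\]
Then
\begin{equation} \label{eq:square}
  aH+\kappa^2c^2=p^2+\beta^2\Delta_0+2\beta\kappa\Delta_1.
\end{equation}
\end{block}

\begin{block} \label{block:entries}
{\bf The entries.}
From now on, these letters stand for the following polynomials in
$T,x,y,z,\gamma$:
\begin{gather*}
  a=5y-4Tx+3T^4,\qquad b=5z+Ty-3T^2x,\qquad c=x-2T^3,\\
  d=5x^2-4Tz-2T^2y+5\gamma,\qquad e=y+2Tx,\\
  \alpha=-2T^2,\qquad \beta=-15T,\qquad \kappa=25x-3T^3.
\end{gather*}
This gives $p=25(x^2-T^2y-3Tz)$. If $T,x,y,z,\gamma$ have degrees $1,3,4,5,6$,
then all these polynomials are homogeneous. The degrees of $a,b,c,d,e$ are
$4,5,3,6,4$, and those of $\Delta_0,\Delta_1,\Delta_2,\kappa,H$ are $10,8,9,3,8$.

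Under the substitution
\begin{equation} \label{eq:param}
  x=r^2(r+T),\qquad y=r^4,\qquad z=r^5,\qquad\gamma=0
\end{equation}
we find, with $q_1=5r^2+6Tr+3T^2$ and $q_2=r^2+2Tr+2T^2$, that
\begin{equation} \label{eq:values}
\begin{gathered}
  a=(r-T)^2q_1,\qquad b=r^2(r-T)q_1,\qquad d=r^4q_1,\\
  c=(r-T)q_2,\qquad e=r^2q_2,\qquad p=25r^5(r-T).
\end{gathered}
\end{equation}
Thus the second row of the matrix becomes $\xi=r^2/(r-T)$ times the first one,
and the three minors vanish.
\end{block}

\begin{definition} \label{def:Xj}
Fix $k\geq1$. For $0\leq j\leq k$ set
\[
  n_j=20(k-j)+3,\qquad m_j=(7n_j+1)/2=70(k-j)+11.
\]
For $1\leq j\leq k$, substitute $T=t^{2j}$ and $\gamma=t^{12j+n_j}$ in
\ref{block:entries}, and set
\[
  G_1=-\kappa^2z^5,\qquad G_2=Hz^5+t^{66j+m_j}.
\]
The germ $(X_j,0)\subset(\C^4,0)$ is defined, in the coordinates $t,x,y,z$, by the
two equations
\[
  \Delta_0=G_1,\qquad F=G_2.
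\]
\end{definition}

\section{The weighted blow-ups of the germs} \label{s:blowup}

In this section we fix $1\leq j\leq k$, and apply proposition~\ref{prop:twist},
with this value of $j$, to both $X_0$ and $X_j$. The semigroups will be
\[
  S_0=\langle4,10,35\rangle,\qquad S_1=\langle6,8,10,37,39\rangle.
\]

\begin{lemma} \label{lem:X0}
Embed $X_0$ in $\C^4$ by adding the coordinate $w=z^2-x^5+t^{n_0}$, and give
$t,x,z,w$ the weights $1,4j,10j,35j$. Then $X_0$ is of splice type $n_0$, it has a
cone of type $(S_0,j)$, and $X_0^\flat$ is of splice type $n_j$.
\end{lemma}

\begin{proof}
The equations are $z^2-x^5+t^{n_0}=w$ and $w^2=z^7+t^{m_0}$. They are of splice
type $n_0$, since $\wt_1(w)>20n_0$. As $n_0>20j$ and $m_0>70j$, their initial
forms for the given weights are $z^2-x^5$ and $w^2-z^7$. This is a regular
sequence, so it generates the initial ideal. Hence $R$ is free over $\C[t,x]$ with
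basis $1,z,w,zw$. Map $x,z,w$ to $\rho^4,\rho^{10},\rho^{35}$. The exponents
$0,10,35,45$ are distinct modulo $4$, and so this identifies $R$ with
$\C[t]\otimes\C[S_0]$. Thus $X_0$ has a cone of type $(S_0,j)$.

The germ $X_0^\flat$ satisfies
\[
  z^2-x^5+t^{n_j}=t^{15j}w,\qquad w^2=z^7+t^{m_j}.
\]
These equations are of splice type $n_j$. They define a reduced irreducible
surface by theorem~\ref{thm:splice}, which must therefore be $X_0^\flat$.
\end{proof}

\begin{lemma} \label{lem:cone}
Embed $X_j$ in $\C^6$ by adding the coordinates $w_1=\Delta_1$ and $w_2=\Delta_2$,
and give $t,x,y,z,w_1,w_2$ the weights $1,6j,8j,10j,37j,39j$. Then $X_j$ is a two
dimensional complete intersection with a cone of type $(S_1,j)$.
\end{lemma}

\begin{proof}
By \eqref{eq:syz}, the following nine relations hold on $X_j$:
\begin{equation} \label{eq:nine}
\begin{aligned}
  \Delta_0&=G_1, &\quad aw_2-bw_1&=-cG_1, &\quad w_1^2&=aG_2-c^2G_1,\\
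  \Delta_1&=w_1, &\quad bw_2-dw_1&=-eG_1, &\quad w_1w_2&=bG_2-ceG_1,\\
  \Delta_2&=w_2, &\quad cw_2-ew_1&=-G_2,  &\quad w_2^2&=dG_2-e^2G_1.
\end{aligned}
\end{equation}
The weights of $T,x,y,z$ are $2j$ times their degrees in \ref{block:entries},
whereas $\gamma$ has weight larger than $12j$. We indicate initial forms by a bar.
For the polynomials of \ref{block:entries} they are obtained by setting
$\gamma=0$. Furthermore, $\bar G_1=-\kappa^2z^5$ and $\bar G_2=\bar Hz^5$ have
weights $62j$ and $66j$.

In the first column of \eqref{eq:nine}, the left hand sides have weights
$20j,16j,18j$, and the right hand sides have weights $62j,37j,39j$. In the second
column these weights are $47j,49j,45j$ and $68j,70j,66j$. In the third column the
two sides have equal weights. Therefore the initial ideal of $X_j$ contains the
ideal $\mathfrak a$ generated by
\begin{gather*}
  \bar\Delta_0,\quad\bar\Delta_1,\quad\bar\Delta_2,\qquad
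  aw_2-bw_1,\quad bw_2-\bar dw_1,\quad cw_2-ew_1,\\
  w_1^2-a\bar G_2+c^2\bar G_1,\quad
  w_1w_2-b\bar G_2+ce\bar G_1,\quad
  w_2^2-\bar d\bar G_2+e^2\bar G_1.
\end{gather*}
Set $A=\C[t,x,y,z,w_1,w_2]/\mathfrak a$.

We define a graded homomorphism $\phi:A\to\C[t,\rho]$ by \eqref{eq:param}, with
$r=\rho^2$ and $T=t^{2j}$, and by
\[
  w_1\mapsto25(r-T)\rho^{35},\qquad w_2\mapsto25r^2\rho^{35}.
\]
To see that $\phi$ is well defined, note that $\phi(w_2)=\xi\phi(w_1)$, so the
first six generators map to zero by \eqref{eq:values}. By \eqref{eq:square}, the
polynomial $a\bar G_2-c^2\bar G_1$ maps to $p^2z^5=625(r-T)^2r^{35}=\phi(w_1)^2$.
This settles the seventh generator. Multiplying this equality by $\xi$ and by
$\xi^2$ settles the last two.

Modulo $t$ and $x$ we have $(a,b,c,\bar d,e)=(5y,5z,0,0,y)$. So, in $A/(t,x)$,
\[
  y^2=yz=z^2=0,\qquad yw_2=zw_1,\qquad zw_2=yw_1=0,
\]
and $w_1^2,w_1w_2,w_2^2$ are polynomials in $y,z$. By the graded Nakayama lemma,
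$A$ is generated as a $\C[t,x]$-module by
\[
  1,\quad y,\quad z,\quad w_1,\quad w_2,\quad zw_1.
\]
Modulo $t$, the map $\phi$ sends $x$ to $\rho^6$, and these six elements to
nonzero multiples of $\rho^s$ with $s=0,8,10,37,39,47$. These exponents are
distinct modulo $6$. It follows that $A/tA\to\C[\rho]$ is injective with image
$\C[S_1]$. It also follows that the images of the six generators are linearly
independent over $\C[t,x]$, so that $\phi$ is injective.

Thus $A$ is a two dimensional domain. Its quotient $R$ has dimension
$\dim X_j\geq2$, since $X_j$ is given by two equations in $\C^4$. Hence $R=A$ and
$\dim X_j=2$. We have verified condition (c) of definition~\ref{def:cone}, and (a)
is clear. Condition (b) holds because $R$ contains $\rho^8$ and $\rho^{39}$.
\end{proof}

\begin{lemma} \label{lem:flat}
The germ $X_j^\flat$ is isomorphic, by a map preserving $t$, to a germ of splice
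type $n_j$.
\end{lemma}

\begin{proof}
Write $n=n_j$, $m=m_j$, $w=w_1$ and $\tau=t^{21j}$. In this proof the polynomials
of \ref{block:entries} are evaluated at $T=1$ and $\gamma=t^n$. Apply the
substitution of definition~\ref{def:cone} to four of the relations
\eqref{eq:nine}, and divide by powers of $t$. We find that $X_j^\flat$ satisfies
\begin{align}
  aw_2&=bw+\tau c\kappa^2z^5,        \label{eq:f1}\\
  \Delta_1&=\tau w,                  \label{eq:f2}\\
  \Delta_0&=-\tau^2\kappa^2z^5,      \label{eq:f3}\\
  w^2&=(aH+\kappa^2c^2)z^5+at^m.     \label{eq:f4}
\end{align}
It is enough to show that these four equations define a germ of splice type $n$.
Indeed, such a germ is a reduced irreducible surface, and it contains the two
dimensional germ $X_j^\flat$.

Since $a(0)=3$, equation \eqref{eq:f1} eliminates $w_2$, which does not occur in
the other three. Next, we have
\[
  \Delta_1=5(y-x^2+2z+xy-xz+y^2).
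\]
So \eqref{eq:f2} expresses $y$ as a convergent series in $t,x,z,w$, and
\begin{equation} \label{eq:y}
  y\equiv x^2 \pmod{(x^3,z,w)}.
\end{equation}
We are left with two equations in $t,x,z,w$.

For the first one, expanding $\Delta_0$ gives the polynomial identity
\begin{multline*}
  \Delta_0+\tfrac15(6-20x+5y+20z)\Delta_1\\
  =15(z^2-xy^2)+5at^n+5(3xyz+y^3-4xz^2+4y^2z).
\end{multline*}
By \eqref{eq:y}, we have $\wt_1(y)=8n$ and $\wt_1(y-x^2)>8n$. The right hand side
therefore equals $15(z^2-x^5+t^n)$ up to terms with $\wt_1>20n$. All multiples of
$\Delta_1=\tau w$ and of $z^5$ also have $\wt_1>20n$. Hence \eqref{eq:f3} takes
the form
\[
  15(z^2-x^5+t^n)+h_1=0,\qquad\wt_1(h_1)>20n.
\]

For the second one, we use \eqref{eq:square}, \eqref{eq:f2} and \eqref{eq:f3} to
replace \eqref{eq:f4} with
\begin{equation} \label{eq:f5}
  w^2=z^5\big(p^2-\beta^2\kappa^2\tau^2z^5+2\beta\kappa\tau w\big)+at^m.
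\end{equation}
Here
\[
  p=25(x^2-y-3z)=-25z+25(xy-xz+y^2)-5\tau w.
\]
We have $\wt_2(z)=10m=35n+5$, and $\wt_2(y)=28n$ by \eqref{eq:y}. So each of $xy$,
$xz$, $y^2$ and $w$ has larger weight $\wt_2$ than $z$. Moreover, $z^5$ and $w$
have larger weight than $z^2$. Hence \eqref{eq:f5} takes the form
\[
  w^2-625z^7-3t^m+h_2=0,\qquad\wt_2(h_2)>70m. \qedhere
\]
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}]
By lemma~\ref{lem:X0} and theorem~\ref{thm:splice}, the germ $X_0$ is an isolated
singularity, its link $\Sigma$ is an integral homology sphere, and
$\sigma(X_0)=8\lambda(\Sigma)$.

Let $1\leq j\leq k$. By lemmas~\ref{lem:X0}, \ref{lem:cone} and \ref{lem:flat},
the germs $X_0$ and $X_j$ have cones of types $(S_0,j)$ and $(S_1,j)$, and both
$X_0^\flat$ and $X_j^\flat$ are of splice type $n_j$. By
theorem~\ref{thm:splice}, the latter two germs are normal, have the same embedded
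resolution graph of $t$, and have the same geometric genus.
Proposition~\ref{prop:twist} now shows that $X_j$ is an isolated singularity, and
that $X_j$ and $X_0$ have a common good resolution graph. Their oriented links are
the plumbed manifold of this graph.

The gaps of the two semigroups are
\[
\begin{split}
  \N\setminus S_0&=\{2,6\}\cup\{1,3,\ldots,33\}\cup\{37,41\},\\
  \N\setminus S_1&=\{2,4\}\cup\{1,3,\ldots,33\}\cup\{35,41\}.
\end{split}
\]
Their sums are $375$ and $371$. Therefore, by proposition~\ref{prop:twist}(ii),
\[
  p_g(X_j)=p_g(X_j^\flat)+371j=p_g(X_0^\flat)+375j-4j=p_g(X_0)-4j.
\]
The formulae for $\mu$ and $\sigma$ follow from \eqref{eq:LD}.
\end{proof}

\begin{cor}
No invariant of oriented integral homology spheres computes $p_g$, $\mu$ or
$\sigma$ for all isolated complete intersection surface singularities in $\C^4$
having such a link. The germs $X_1,\ldots,X_k$ violate the Casson Invariant
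Conjecture, and they are not of splice type, although their link is the link of a
splice type hypersurface.
\end{cor}

\begin{proof}
This follows from theorem~\ref{thm:main}, since all germs of splice type with an
integral homology sphere link satisfy $\sigma=8\lambda$ by \cite{NO-Casson}.
\end{proof}

\begin{rem}
(i) The semigroups $S_0$ and $S_1$ are symmetric numerical duplications, in the
sense of D'Anna and Strazzanti \cite{DS}, of the two semigroups of genus two,
$\langle2,5\rangle$ and $\langle3,4,5\rangle$. The relations $\Delta_i=w_i$ lower
the embedding dimension in the same way as in Teissier's deformation of a
monomial curve to a plane branch \cite{Teissier}.

(ii) For $j\geq1$, the two equations of $X_j$ have ordinary initial forms $-25z^2$
and $5y^3-10xyz$. So $X_j$ has embedding dimension $4$ and multiplicity $6$,
whereas $X_0$ has multiplicity $4$. Theorem~\ref{thm:main} does not decide whether
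two \emph{hypersurfaces} with the same rational homology sphere link can have
different geometric genera.
\end{rem}

\section{Examples} \label{s:ex}

\begin{example}
We compute the invariants in theorem~\ref{thm:main}. Consider the germ
$z^2-x^5+t^n=w^2-z^7-t^m=0$. Its section $t=0$ is the monomial curve of $S_0$,
which has $21$ gaps, and so has Milnor number $42$. The Jacobian minors with
respect to $x,z,w$ generate the ideal $(x^4z^6,x^4w,zw)$. Its colength is the sum
of the colengths of $(w,x^4z^6)$ and $(x^4,z)$, that is, $(28n+30m)+8n$. The
L\^e--Greuel formula gives $\mu=36n+30m-42$.

For $n=3$ this is $396$, and the link is a splice of the Brieskorn spheres
$\Sigma(3,4,5)$ and $\Sigma(2,7,55)$. The corresponding Brieskorn singularities
have signatures $-16$ and $-192$. The Casson invariant is additive under splicing,
so $\sigma=-208$, and $p_g=(\mu+\sigma)/4=47$. Applying
proposition~\ref{prop:twist} to $X_0$ with $j=k$, we conclude that
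\[
  p_g(X_j)=375k+47-4j,\qquad \mu(X_j)=2820k+396-48j.
\]
For $k=1$ the two geometric genera are $422$ and $418$.
\end{example}

\begin{example}
If we allow $H_1=\Z/2$, there is a much smaller pair. The first germ is the Newton
nondegenerate double point
\[
  V_0=\{z^2=x^5y^5+x^{11}+y^{11}\}.
\]
Its blow-up with weights $(1,1,5)$ is smooth. The exceptional curve
$z^2=x^5y^5$ is rational, has two cusps of type $(2,5)$, and has
self-intersection $-2$. So the link has $H_1=\Z/2$.

For the second germ, take coordinates $T,u,x,v$ of weights $1,2,3,3$. In
\ref{block:entries} set $\gamma=T^7$, and define the polynomials $y,z$ by solving
$a=u^2$ and $b=uv$. Let
\[
  V_1=\{d=v^2,\ ue=vc\}\subset\C^4.
\]
The initial forms of the two equations have degree $6$, and for $T=0$ they become
$5x^2=v^2$ and $u^3=5vx$. This is a reduced curve, consisting of the origin and
two free orbits. Hence $R$ is a complete intersection, $\C^*$ acts freely on
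$\Spec R\setminus\{0\}$, and $\cO_C(1)$ is a line bundle of degree $2$. By
\eqref{eq:values}, the conic $s^2=q_1(r,T)$ maps to $C$ by
\[
  u=(r-T)s,\qquad x=r^2(r+T),\qquad v=r^2s.
\]
The image contains both points of $C\cap\{T=0\}$. These are smooth points of $C$,
and every component of $C$ contains one of them. So $C$ is integral. The map is
birational, since $r=z/y$ and $s=v/r^2$.

Both graded rings have $a$-invariant $3$, so $\dim H^2_\m(R)_i=\dim R_{3-i}$. In
particular, $C$ has arithmetic genus $\dim R_3=4$. Consider the two points $T=1$,
$r=0$ of the conic. They have different images. At each of them the ring
$B=\C+\C x+r^4\C\{r\}$ contains $x,y,z$. So it contains $u$, a square root of the
unit $a$, as well as $v=b/u$. The ring $B$ is that of a $(2,5)$ cusp, with delta
invariant $2$. Since the delta invariants of $C$ add up to $4$, these two cusps
are precisely the singularities of $C$.

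At these points $W$ is smooth: its first equation contains the term
$5\varepsilon T^7$, while the second one is independent of $\varepsilon$ and has
nonzero derivative with respect to $v$. So the blow-up of $V_1$ is smooth, and its
exceptional curve has the same description as that of $V_0$. The links of $V_0$
and $V_1$ therefore agree. By lemma~\ref{lem:pg}, in both cases $p_g$ is the
number of monomials of weight at most $3$, that is,
\[
  p_g(V_0)=1+2+3+4=10,\qquad p_g(V_1)=1+1+2+4=8.
\]
\end{example}

\end{document}
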